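\documentclass[11pt, a4paper]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{theorem}
\usepackage{enumerate}

\theoremstyle{change}
\newtheorem{thm}{Theorem.}
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{prop}[thm]{Proposition.}
\newtheorem{cor}[thm]{Corollary.}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\newcommand{\proof}{\textbf{Proof. }}
\newcommand{\proofend}{\hfill $\Box$}

\begin{document}
\begin{center}
{\large{\textbf{On uniform approximation by inner functions}}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
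\end{center}

\vspace{.5cm}

\begin{center}
\parbox{12cm}{\small We determine the uniformly closed convex hull of the inner functions on
strictly pseudoconvex and on bounded symmetric domains in $\C^n$. A bounded analytic function $f$
of norm less than one belongs to this hull if and only if $|f|^2+|g|^2=1$ almost everywhere on the
Shilov boundary for some bounded analytic function $g$. In this case $f$ is a uniform limit of
sums of three inner functions. In particular, Fisher's theorem extends to the unit ball: the hull
contains the closed unit ball of the ball algebra. A parallel criterion describes the uniform limits of
quotients of inner functions and shows that they include all continuous unimodular functions on
the sphere. Both criteria are valid in every weak$^*$ closed unital subalgebra of $L^\infty(\mu)$.}
\end{center}

\vspace{1cm}

\centerline{\textbf{\S1 \, Introduction and main results}}

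\vspace{.5cm}

Throughout this paper $D\subset\C^n$ stands for a smoothly bounded strictly pseudoconvex domain or
a circled bounded symmetric domain, the main examples being the ball $\B_n$ and the polydisc $\D^n$.
We write $A(D)$ for the algebra of continuous functions on $\overline D$ that are analytic on $D$,
$S$ for its Shilov boundary, and $\sigma$ for the normalized surface measure on $S$. Passing to
boundary values identifies $H^\infty(D)$ isometrically with a weak$^*$ closed subalgebra of
$L^\infty(\sigma)$; see \cite{DE}. Its unimodular elements are the inner functions. We study
the problem of deciding which functions can be approximated \emph{uniformly}, that is, in the norm
$\|\cdot\|$ of $L^\infty(\sigma)$, by convex combinations or by quotients of inner functions.

On the unit disc the answer is given by three classical theorems (see \cite{MR} for a survey).
Fisher \cite{fisher} proved that the closed convex hull of the finite Blaschke products is the closed
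unit ball of $A(\D)$. Douglas and Rudin \cite{DR} showed that each unimodular function in
$L^\infty(\T)$ is a uniform limit of quotients of inner functions. Building on their result,
Marshall \cite{marshall} proved that the closed convex hull of the inner functions is the closed
unit ball of $H^\infty(\D)$. Abstract versions of his argument are due to Bernard, Garnett and
Marshall \cite{BGM}.

The polydisc has many rational inner functions. They yield Fisher's theorem for $A(\D^n)$
(Rudin \cite{rudin-convex}) and the Douglas--Rudin theorem for continuous functions (McDonald, see
\cite[\S1]{KRT}). Marshall's theorem, however, fails for $n\geq 2$, as was shown by Kon \cite{kon}.
On the ball $\B_n$ with $n\geq2$, non-constant inner functions were found only in 1982, by
Aleksandrov \cite{aleks82} and L\o w \cite{low}, and none of them is continuous at any boundary point.
The inner functions are weak$^*$ dense in the closed unit ball of $H^\infty(\B_n)$, and their quotients
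approximate every unimodular function almost everywhere, but in general not uniformly
\cite{aleks82, rudin-jfa, rudin-cbms}. In the recent work of Kumar, Rastogi and Tripathi \cite{KRT}
the approximation on the sphere holds almost everywhere, also for continuous functions. To the best of
our knowledge it has remained open whether Fisher's theorem holds on the ball, and even whether
the coordinate function $z_1$ lies in the closed linear span of the inner functions.
Our first result answers these questions.

\begin{thm}\label{fisher}
\begin{enumerate}[(a)]
\item Let $N\geq 3$. Every $f\in A(D)$ with $\|f\|\leq N-2$ is a uniform limit of sums
$u_1+\dots+u_N$ of $N$ inner functions. In particular, the uniformly closed convex hull of the inner
functions contains the closed unit ball of $A(D)$.
\item For no $N\geq 2$ does the first assertion of (a) hold with a bound larger than $N-2$.
\item Every continuous unimodular function on $S$ is a uniform limit of quotients of inner functions.
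\end{enumerate}
\end{thm}

The second result identifies all functions that can be approximated. Borrowing a term from the theory
of de Branges--Rovnyak spaces, we call $g\in H^\infty(D)$ a \emph{Pythagorean mate} of
$f\in H^\infty(D)$ if $|f|^2+|g|^2=1$ almost everywhere on $S$.

\begin{thm}\label{marshall}
\begin{enumerate}[(a)]
\item A function $f\in H^\infty(D)$ with $\|f\|<1$ belongs to the uniformly closed convex hull of
the inner functions if and only if it has a Pythagorean mate.
\item A unimodular function $\phi\in L^\infty(\sigma)$ is a uniform limit of quotients of inner
functions if and only if each of the four functions $2\pm\re\phi$, $2\pm\im\phi$ is of the form
$|g|^2$ with $g\in H^\infty(D)$.
\end{enumerate}
\end{thm}

Thus membership in the closed convex hull depends only on the boundary modulus of $f$. For $D=\D$
both conditions are always satisfied by suitable outer functions, so that Theorem \ref{marshall} contains the
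theorems of Marshall and of Douglas and Rudin. Neither of them is used in the proof.

Theorem \ref{marshall} does not depend on the geometry of $D$. Let $\mu$ be any probability measure
and let $H\subset L^\infty(\mu)$ be a weak$^*$ closed subalgebra containing the constants. We put
\[
I=\{u\in H: |u|=1\ \mu\text{-a.e.}\}
\]
and call its elements inner. Let $J$ be the norm-closed linear span of $I$, and let $C^*(I)$ be the
$C^*$-subalgebra of $L^\infty(\mu)$ generated by $I$. An \emph{inner column} is a finite tuple
$F=(F_1,\dots,F_m)\in H^m$ with
\[
|F_1|^2+\dots+|F_m|^2=1\quad\mu\text{-a.e.}
\]
As before, $g$ is a Pythagorean mate of $f$ if $(f,g)$ is an inner column. We denote by $\partial H$
the Shilov boundary of the uniform algebra $H$ and by $\hat f$ the Gelfand transform of $f\in H$.

\begin{thm}\label{main}
We have $J=H\cap C^*(I)$. For $N\geq3$, every $f\in J$ with $\|f\|\leq N-2$ is a uniform limit of
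sums of $N$ inner functions. For $f\in H$ with $\|f\|<1$, the following are equivalent:
\begin{enumerate}[(i)]
\item $f$ is a uniform limit of convex combinations of inner functions,
\item $f$ is a uniform limit of sums of three inner functions,
\item $|f|\in C^*(I)$,
\item $f$ has a Pythagorean mate,
\item $f$ is an entry of an inner column,
\item $\hat f(x)=\hat f(y)$ whenever $x,y\in\partial H$ and $\hat u(x)=\hat u(y)$ for all $u\in I$.
\end{enumerate}
\end{thm}

\begin{thm}\label{quotients}
The uniform closure of $\{u\overline v: u,v\in I\}$ is the set of all unimodular functions in
$C^*(I)$. A real function $\psi\in L^\infty(\mu)$ with $\|\psi\|\leq1$ belongs to $C^*(I)$ if and
only if there are $g_+,g_-\in H$ with $|g_\pm|^2=2\pm\psi$.
\end{thm}

The bound $N-2$ is the one that occurs in the theorem of Kadison and Pedersen \cite{KP} on sums of
unitaries in a $C^*$-algebra. For inner functions it appears to be new even on the disc. There, by
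Frostman's theorem, it shows that the sums of three Blaschke products approximate every function in
the closed unit ball of $H^\infty(\D)$. Theorem \ref{main} also tells us exactly when Marshall's
theorem holds.

\begin{cor}\label{global}
The closed unit ball of $H$ is the norm-closed convex hull of $I$ if and only if $I$ separates the
points of $\partial H$, and this happens if and only if every $f\in H$ with $\|f\|<1$ has a
Pythagorean mate.
\end{cor}

In \S4 we check that these conditions hold on every Riemann surface of Parreau--Widom type and
fail on $\B_n$ and $\D^n$ for $n\geq2$.

The classical proofs end with a device of Bernard \cite{BGM}. If $\|f\|<1$ and $u$ is an inner
function with $u\overline f\in H$, then $f$ is the mean over $\lambda\in\T$ of the inner functions
$(f+\lambda u)/(1+\lambda u\overline f)$. For $f=z_1$ on $\B_n$, $n \geq 2$, the tangential Cauchy--Riemann
equations show that no such $u$ exists. We therefore construct $u_1,\dots,u_N$ simultaneously. As in
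Aleksandrov's work \cite{aleks84}, small $L^2$-steps drive the moduli to one. To keep uniform control
of the sum, we confine all steps to an open subset of $\C\times\D^N$ which is a union of analytic
discs with unimodular boundary values. Deformation along a family of analytic discs is a familiar
technique from Poletsky's theory \cite{poletsky}. In \S2 we adapt it to the algebra $H$, and in \S3
we find the appropriate discs.

We shall use the following theorem of Aleksandrov \cite{aleks84} (see also \cite{DE} and, for the ball,
\cite[Chapter 3]{rudin-cbms}).
\begin{enumerate}
\item[(R)] \emph{If $\nu$ is a Borel probability measure on $S$ and $\psi\in C(S)$ is strictly
positive, then there are $q_j\in A(D)$ with $|q_j|<\psi$ on $S$ and $|q_j|\to\psi$ $\nu$-almost
everywhere.}
\end{enumerate}
For Theorems \ref{main} and \ref{quotients} we need (R) only for Euclidean balls.

\vspace{1cm}

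\centerline{\textbf{\S2 \, A Riemann--Hilbert problem in weak$^*$ closed algebras}}

\vspace{.5cm}

We fix $H\subset L^\infty(\mu)$ as above. Let $\Ccal$ be the $C^*$-subalgebra of $L^\infty(\mu)$
generated by the entries of all inner columns, and put
\[
\Acal=H\cap\Ccal .
\]
Then $\Acal$ is a norm-closed unital algebra. Inner functions are inner columns of length one, so
$C^*(I)\subset\Ccal$ and $J\subset\Acal$. Both inclusions will turn out to be equalities.

On $\C^m$ we use the Euclidean norm $|\cdot|$. For $G\in L^\infty(\mu)^m$, the symbols $\|G\|$ and
$\|G\|_2$ denote the norms of $|G|$ in $L^\infty(\mu)$ and $L^2(\mu)$, and distances refer to
$\|\cdot\|$. The essential range $\Rcal(G)\subset\C^m$ is the smallest closed set that contains almost
all values of $G$. It is compact. If $G\in\Ccal^m$ and $\Phi\in C(\Rcal(G))$, then
$\Phi\circ G\in\Ccal$ by the Stone--Weierstrass theorem.

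The first lemma is a form of the tightness of the ball algebra \cite{CG}. We give a direct proof
based on Leibenzon's operators \cite[Section 6.6]{rudin-ball}. Let $\Sigma=\partial\B_m$. A sequence of
polynomials in $\C[z_1,\dots,z_m]$ will be called a \emph{null sequence} if it is uniformly bounded on
$\B_m$ and tends to zero uniformly on compact subsets of $\B_m$.

\begin{lem}\label{tight}
If $(p_k)$ is a null sequence and $\Phi\in C(\Sigma)$, then the distance in $C(\Sigma)$ from
$\Phi p_k$ to $\C[z_1,\dots,z_m]$ tends to zero.
\end{lem}

\proof
For a polynomial $p$ and $1\leq j\leq m$, define the polynomial
\[
(L_jp)(z)=\int_0^1(\partial_jp)(tz)\,dt .
\]
Let $\zeta\in\Sigma$ and $\xi=e_j-\overline\zeta_j\zeta$, where $e_j$ is the $j$-th unit vector. Then
$\xi\perp\zeta$, $|\xi|\leq1$, and
\begin{equation}\label{leib}
(L_jp)(\zeta)-\overline\zeta_j\big(p(\zeta)-p(0)\big)=\int_0^1p'(t\zeta)\xi\,dt .
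\end{equation}
The points $t\zeta+\lambda\xi$ with $|\lambda|^2\leq1-t^2$ lie in $\overline\B_m$. Cauchy's estimate
gives
\[
|p'(t\zeta)\xi|\leq\|p\|_\Sigma\,(1-t^2)^{-1/2},
\]
and the right-hand side is integrable over $[0,1)$. For fixed $t<1$ we have
$\sup_{\zeta\in\Sigma}|p_k'(t\zeta)\xi|\to0$. Hence (\ref{leib}) and dominated convergence imply that
$\|L_jp_k-\overline z_jp_k\|_\Sigma\to0$. In particular $(L_jp_k)_k$ is uniformly bounded on $\B_m$,
and so it is again a null sequence.

By induction, for every multi-index $\alpha$ there is a null sequence $(q_k)$ with
$\|q_k-\overline z^\alpha p_k\|_\Sigma\to0$. This proves the assertion for
$\Phi=z^\beta\overline z^\alpha$. These functions span a dense subspace of $C(\Sigma)$, and $(p_k)$ is
bounded.
\proofend

\begin{prop}\label{mult}
Let $\phi_1,\dots,\phi_l\in\Ccal$. Then there is a sequence $(h_j)$ in $\Acal$ with $\|h_j\|\leq1$,
\[
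\|h_j\|_2\to1\qquad\text{and}\qquad\dist(\phi_ih_j,\Acal)\to0\quad(i=1,\dots,l).
\]
\end{prop}

\proof
By approximation and a diagonal argument, we may suppose that the $\phi_i$ are polynomials in the
entries of finitely many inner columns $F^{(1)},\dots,F^{(s)}$ and in their conjugates. The
concatenation $F=s^{-1/2}(F^{(1)},\dots,F^{(s)})$ is an inner column, of length $m$ say, and
$\phi_i=\Phi_i\circ F$ with $\Phi_i\in C(\Sigma)$. Let $\nu$ be the image of $\mu$ under $F$. It is a
probability measure on $\Sigma$.

For each $\zeta\in\Sigma$, the linear forms on $\C^m$ that vanish at $\zeta$ form a Lebesgue null set.
By Fubini's theorem there is a linear form $\ell$ with $\nu(\{\ell=0\})=0$. Given $k\geq2$, choose
$\delta>0$ with $\nu(\{|\ell|\geq\delta\})>1-k^{-2}$. Apply (R) on $\B_m$ to
$\psi=1/\max(|\ell|,\delta)$. Since the polynomials are dense in $A(\B_m)$, we obtain a polynomial $q$
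such that $r_k=\ell q$ satisfies
\[
r_k(0)=0,\qquad\|r_k\|_\Sigma\leq1,\qquad\int|r_k|^2\,d\nu>1-k^{-2}.
\]
Put $p_k=r_k^k$. The Schwarz lemma gives $|p_k(z)|\leq|z|^k$ on $\B_m$, so $(p_k)$ is a null sequence.
By Jensen's inequality, $\int|p_k|^2d\nu\geq(1-k^{-2})^k\to1$. Every polynomial in $F_1,\dots,F_m$
belongs to $\Acal$. Therefore Lemma \ref{tight} shows that the functions $h_k=p_k\circ F$ have the
required properties.
\proofend

The next lemma takes the place of an iteration. Let $\Fcal$ be a non-empty bounded subset of a complex
Hilbert space with norm $\|\cdot\|_2$. For $x\in\Fcal$, define
\[
V(x)=\sup\Big\{\sum_{k=1}^M\|x_k\|_2^2:\ x+\sum_{k=1}^M\lambda^kx_k\in\Fcal\ \text{ for all }
\lambda\in\T\Big\},
\]
where $x_1,\dots,x_M$ runs through the finite sequences in the Hilbert space.

\begin{lem}\label{far}
There is a norm-convergent sequence $(y_j)$ of elements of $\Fcal$ with $V(y_j)\to0$.
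\end{lem}

\proof
By a theorem of Edelstein \cite{edelstein}, the points of a uniformly convex Banach space that have a
farthest point in a given non-empty closed bounded set are dense. So there are a vector $a$ and a point $y$ in
the norm closure of $\Fcal$ such that $\|x-a\|_2\leq\|y-a\|_2$ for all $x\in\Fcal$. Integration over
$\lambda\in\T$ shows that
\[
\|x-a\|_2^2+V(x)\leq\|y-a\|_2^2\qquad(x\in\Fcal).
\]
Any sequence in $\Fcal$ with limit $y$ will therefore do.
\proofend

We can now solve the boundary value problem on which all our results rest.

\begin{thm}\label{RH}
Let $\phi\in\Ccal$, $Y=\Rcal(\phi)$, and let $\rho:Y\to(0,\infty)$ be continuous. Let $\Omega$ be an open
subset of $Y\times\C^N$ such that $|w|<\rho(y)$ for all $(y,w)\in\Omega$. Assume that
\begin{enumerate}[(a)]
\item for each $(y,w)\in\Omega$ there is an analytic map $\gamma:\D\to\C^N$ with $\gamma(0)=w$ and
$\{y\}\times\gamma(\D)\subset\Omega$ whose radial limits have norm $\rho(y)$ almost everywhere on $\T$,
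\item there is a tuple $G_0\in\Acal^N$ with $\Rcal(\phi,G_0)\subset\Omega$.
\end{enumerate}
Then there is a tuple $u\in H^N$ such that $|u|=\rho\circ\phi$ and $(\phi,u)\in\overline\Omega$ almost
everywhere.
\end{thm}

\proof
The set
\[
\Fcal=\{G\in\Acal^N:\ \Rcal(\phi,G)\subset\Omega\}\subset L^2(\mu)^N
\]
is non-empty and uniformly bounded. Put $\Delta(y,w)=\rho(y)^2-|w|^2$. This function is continuous and
strictly positive on $\Omega$. We claim that
\begin{equation}\label{gain}
V(G)\geq\frac14\int\Delta(\phi,G)\,d\mu\qquad(G\in\Fcal).
\end{equation}
Fix $G\in\Fcal$. Let $K=\Rcal(\phi,G)$ and let $\nu$ be the image of $\mu$ under $(\phi,G)$.

Let $x=(y,w)\in K$ and choose $\gamma$ as in (a). The square of the norm of $\gamma-w$ in
$H^2(\D,\C^N)$ equals $\Delta(x)$. We replace $\gamma(\lambda)$ by $\gamma(r\lambda)$ with $r<1$ close to
$1$ and then truncate the Taylor series. This gives a polynomial map $P:\C\to\C^N$ with $P(0)=0$ and
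\begin{equation}\label{local}
\{y\}\times\big(w+P(\overline\D)\big)\subset\Omega,\qquad\|P\|_{H^2}^2>\tfrac12\Delta(y,w).
\end{equation}
For fixed $P$, the points $(y,w)\in K$ satisfying (\ref{local}) form an open subset of $K$. By
compactness there are an open cover $O_1,\dots,O_s$ of $K$ and polynomial maps $P_1,\dots,P_s$
vanishing at $0$ such that (\ref{local}) holds with $P=P_i$ on $O_i$.

By inner regularity we can find pairwise disjoint compact sets $K_i\subset O_i$ with
\[
\sum_{i=1}^s\int_{K_i}\Delta\,d\nu\geq\frac12\int_K\Delta\,d\nu .
\]
Choose continuous functions $\chi_i:K\to[0,1]$ with pairwise disjoint supports such that $\chi_i=1$ on
$K_i$ and $\operatorname{supp}\chi_i\subset O_i$. Write
\[
Q(x,\lambda)=\sum_{i=1}^sP_i(\chi_i(x)\lambda)=\sum_{k=1}^M\alpha_k(x)\lambda^k,
\qquad\alpha_k\in C(K)^N .
\]
At each point of $K$ at most one $\chi_i$ is non-zero. Hence the compact set
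\[
L=\{(y,w+Q(x,\lambda)):\ x=(y,w)\in K,\ |\lambda|\leq1\}
\]
is contained in $\Omega$, and $\sum_k|\alpha_k|^2=\|P_i\|_{H^2}^2>\Delta/2$ on $K_i$. The tuples
$a_k=\alpha_k\circ(\phi,G)\in\Ccal^N$ thus satisfy
\begin{equation}\label{coeff}
\sum_{k=1}^M\|a_k\|_2^2\geq\frac14\int_K\Delta\,d\nu .
\end{equation}
Fix $\eta>0$ such that the compact set $L_\eta=\{(y,w+w'):(y,w)\in L,\ |w'|\leq\eta\}$ lies in $\Omega$.

Let $(h_j)$ be the sequence given by Proposition \ref{mult} for the components of $a_1,\dots,a_M$. Since
$h_j^{k-1}$ belongs to the closed unit ball of $\Acal$, there are $b_{k,j}\in\Acal^N$ with
\[
\|b_{k,j}-a_kh_j^k\|\stackrel{j}{\longrightarrow}0\qquad(k=1,\dots,M).
\]
For each $\lambda\in\T$, almost all values of $(\phi,G+\sum_k\lambda^ka_kh_j^k)$ lie in $L$, because
$|\lambda h_j|\leq1$. As soon as $\sum_k\|b_{k,j}-a_kh_j^k\|\leq\eta$, the essential range of
$(\phi,G+\sum_k\lambda^kb_{k,j})$ is therefore contained in $L_\eta$, and so
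\[
G+\sum_{k=1}^M\lambda^kb_{k,j}\in\Fcal\qquad(\lambda\in\T).
\]
Moreover $|h_j|\to1$ in measure, whence $\|b_{k,j}\|_2\to\|a_k\|_2$. Together with (\ref{coeff}) this
proves (\ref{gain}).

By Lemma \ref{far} there is a sequence $(G_j)_{j\geq1}$ in $\Fcal$ which converges in $L^2(\mu)^N$ to some $u$ and
satisfies $V(G_j)\to0$. We may assume that it converges almost everywhere. Being uniformly bounded, it
also converges weak$^*$. Hence $u\in H^N$ and $(\phi,u)\in\overline\Omega$ almost everywhere. The function
$\Delta(\phi,u)$ is non-negative, and its integral vanishes by (\ref{gain}). Thus $|u|=\rho\circ\phi$.
\proofend

For $a\in\D$ we write $\tau_a(z)=(z+a)/(1+\overline az)$. For $w\in\D^N$ we let
$\tau_w=\tau_{w_1}\times\dots\times\tau_{w_N}$ act coordinatewise on $\overline\D^N$. The automorphism
$\tau_{w'}\circ\tau_w^{-1}$ maps $w$ to $w'$. As $w'\to w$, it and its inverse converge to the identity
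uniformly on $\overline\D^N$.

\begin{cor}\label{modulus}
If $\psi\in\Ccal$ is positive and invertible, then $\psi=|g|$ for some $g\in H$.
\end{cor}

\proof
Apply Theorem \ref{RH} with $N=1$, $\phi=\psi$, $\rho(y)=y$, $\Omega=\{(y,w):|w|<y\}$ and $G_0=0$.
Condition (a) holds with $\gamma=y\,\tau_{w/y}$.
\proofend

The second consequence transfers approximate identities between inner functions from the unit disc
to $H$. No continuous dependence of the one-variable solutions on the parameters is required.

\begin{cor}\label{transfer}
Let $\phi\in\Ccal$, $G_0\in\Acal^N$ and $\epsilon>0$, and let
$\Phi:\Rcal(\phi)\times\overline\D^N\to\C$ be continuous. Suppose that for every
$(y,w)\in\Rcal(\phi,G_0)$ we have $w\in\D^N$ and there is an $N$-tuple $\gamma$ of inner functions on $\D$
with
\begin{equation}\label{adm}
\gamma(0)=w\qquad\text{and}\qquad\sup_{\lambda\in\D}|\Phi(y,\gamma(\lambda))|<\epsilon .
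\end{equation}
Then there is a tuple $u\in I^N$ with $\|\Phi(\phi,u)\|\leq\epsilon$.
\end{cor}

\proof
Let $Y=\Rcal(\phi)$, and let $\Omega$ be the set of all $(y,w)\in Y\times\D^N$ for which (\ref{adm}) holds
with some $N$-tuple $\gamma$ of inner functions on $\D$. Fix such $y$, $w$ and $\gamma$.

If $(y',w')$ is close to $(y,w)$, then $\tau_{w'}\circ\tau_w^{-1}\circ\gamma$ is a tuple of inner functions
which satisfies (\ref{adm}) for $(y',w')$, since $\Phi$ is uniformly continuous. So $\Omega$ is open in
$Y\times\C^N$. By the maximum principle $\gamma(\D)\subset\D^N$, and for $a\in\D$ the tuple
$\gamma\circ\tau_a$ shows that $(y,\gamma(a))\in\Omega$. Hence Theorem \ref{RH} applies with
$\rho=\sqrt N$. The resulting tuple $u\in H^N$ satisfies $|u_i|\leq1$, $\sum_i|u_i|^2=N$ and
$|\Phi(\phi,u)|\leq\epsilon$ almost everywhere. The first two conditions force each $u_i$ to be inner.
\proofend

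\vspace{1cm}

\centerline{\textbf{\S3 \, Sums and quotients of inner functions}}

\vspace{.5cm}

In order to use Corollary \ref{transfer} for sums, we need inner functions on $\D$ whose sum is nearly a
given constant and whose values at the origin depend analytically on that constant. They are supplied by
the fibres of a finite Blaschke product with a double zero at the origin.

\begin{lem}\label{discs}
Let $N\geq3$, $c\in\D$ and $\epsilon>0$. Then there is an $N$-tuple $\gamma$ of inner functions on $\D$
such that $\gamma(0)=(c,\dots,c,0,0)$ and
\[
\sup_{\lambda\in\D}\big|\gamma_1(\lambda)+\dots+\gamma_N(\lambda)-(N-2)c\big|<\epsilon .
\]
\end{lem}

\proof
Put $w=(c,\dots,c,0,0)\in\D^N$ and consider the Blaschke product
\[
B(t)=t^2\Big(\frac{t-c}{1-\overline ct}\Big)^{N-2}.
\]
For $a\in\D$, the equation $B(t)=a$ has $N$ solutions in $\D$, counted with multiplicity. They are the
zeros of the monic polynomial
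\begin{equation}\label{fibre}
t^2(t-c)^{N-2}-a(1-\overline ct)^{N-2}.
\end{equation}
The second term has degree at most $N-2$. So the sum of the solutions is $(N-2)c$ for every $a$.

Let $E\subset\D$ be the finite set of critical values of $B|\D$. Then
$B:\D\setminus B^{-1}(E)\to\D\setminus E$ is an $N$-sheeted covering. Fix $a\in\D\setminus E$ and an
analytic universal covering map $\pi:\D\to\D\setminus E$ with $\pi(0)=a$. It is classical that $\pi$ is
inner. Indeed, if $\pi$ had a limit in $\D\setminus E$ along some radius, then a final segment of that
radius would lie in one sheet over an evenly covered neighbourhood of the limit and would converge in
$\D$, which is absurd. Each point of $E$ is a radial limit only on a null set, since $\pi$ is bounded and
non-constant.

The map $\pi$ has $N$ analytic lifts $\beta_1,\dots,\beta_N:\D\to\D$ with $B\circ\beta_i=\pi$, one through
each point of the fibre over $a$. Distinct lifts differ everywhere. Hence
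$\beta_1(\lambda),\dots,\beta_N(\lambda)$ is the whole fibre over $\pi(\lambda)$, and
\[
\beta_1+\dots+\beta_N=(N-2)c\quad\text{on }\D .
\]
Since $|\beta_i|\geq|B\circ\beta_i|=|\pi|$, each $\beta_i$ is inner. As $a\to0$ in $\D\setminus E$, the
zeros of (\ref{fibre}), suitably numbered, converge to $c,\dots,c,0,0$. So we can make $\beta(0)$ as close
to $w$ as we please. If it is close enough, then $\gamma=\tau_w\circ\tau_{\beta(0)}^{-1}\circ\beta$ has the
required properties.
\proofend

\begin{prop}\label{approx}
\begin{enumerate}[(a)]
\item Every unimodular $\phi\in\Ccal$ is a uniform limit of quotients of inner functions.
\item If $N\geq3$, then every $f\in\Acal$ with $\|f\|\leq N-2$ is a uniform limit of sums of $N$ inner
functions.
\end{enumerate}
Consequently, $\Ccal=C^*(I)$ and $\Acal=J$.
\end{prop}

\proof
Let $\epsilon>0$. For (a), use Corollary \ref{transfer} with $N=2$, $G_0=0$ and $\Phi(y,w)=w_1-yw_2$. For
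$y\in\T$, condition (\ref{adm}) holds with $\gamma(\lambda)=(y\lambda,\lambda)$. We obtain $u_1,u_2\in I$
with $\|u_1\overline u_2-\phi\|=\|u_1-\phi u_2\|\leq\epsilon$.

In (b) we may assume that $\|f\|<N-2$. Put
\[
\phi=\frac f{N-2},\qquad G_0=(\phi,\dots,\phi,0,0)\in\Acal^N,\qquad\Phi(y,w)=\sum_{i=1}^Nw_i-(N-2)y .
\]
Each point of $\Rcal(\phi,G_0)$ has the form $(c,(c,\dots,c,0,0))$ with $c\in\D$. By Lemma \ref{discs} and
Corollary \ref{transfer} there are $u_1,\dots,u_N\in I$ with $\|u_1+\dots+u_N-f\|\leq\epsilon$.

A unital $C^*$-algebra is spanned by its unitaries, so (a) yields $\Ccal\subset C^*(I)$. Part (b) yields
$\Acal\subset J$. The reverse inclusions were noted in \S2.
\proofend

\textbf{Proof of Theorem \ref{main}.}
The first two assertions are contained in Proposition \ref{approx}. Let $f\in H$ with $\|f\|<1$. We show
that each of the six conditions is equivalent to $f\in J$.

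Clearly (i) and (ii) each imply that $f\in J$. Conversely, let $f\in J$. Then (ii) is the case $N=3$ of
Proposition \ref{approx}(b), and (i) follows by applying that result to $Nf$, where $N$ is so large that
$N\|f\|\leq N-2$.

If $f\in J$, then (iii) holds. If (iii) holds, then $(1-|f|^2)^{1/2}$ is a positive invertible element of
$\Ccal$, and Corollary \ref{modulus} gives (iv). Condition (iv) implies (v), and (v) implies that
$f\in H\cap\Ccal=J$.

Every $f\in J$ satisfies (vi). Suppose finally that (vi) holds. The restrictions to $H$ of the characters of
$L^\infty(\mu)$ form a closed boundary for $H$, which contains $\partial H$. So $|\hat u|=1$ on $\partial H$
for all $u\in I$. It follows that the functions $\overline{\hat u}\,\hat g$, with $u\in I$ and $g$ in the
linear span of $I$, form a self-adjoint unital subalgebra of $C(\partial H)$. By (vi) and the
Stone--Weierstrass theorem, its closure contains $\hat f|\partial H$. Since $uf-g\in H$, we have
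\[
\|f-\overline ug\|=\|uf-g\|=\|\hat u\hat f-\hat g\|_{\partial H}
=\|\hat f-\overline{\hat u}\,\hat g\|_{\partial H}.
\]
Hence $f\in H\cap C^*(I)=J$.
\proofend

Since $H$ separates the points of $\partial H$, Corollary \ref{global} follows from the equivalence of (i),
(iv) and (vi).

\textbf{Proof of Theorem \ref{quotients}.}
The first assertion follows from Proposition \ref{approx}. If $\psi\in C^*(I)$ is real and $\|\psi\|\leq1$,
then Corollary \ref{modulus}, applied to $(2\pm\psi)^{1/2}$, provides $g_\pm$. Conversely, if
$|g_\pm|^2=2\pm\psi$, then $(g_+/2,g_-/2)$ is an inner column, and $\psi=|g_+|^2-2\in\Ccal=C^*(I)$.
\proofend

\textbf{Proof of Theorem \ref{marshall}.}
Take $H=H^\infty(D)\subset L^\infty(\sigma)$. Part (a) is the equivalence of (i) and (iv) in Theorem
\ref{main}. For (b), apply Theorem \ref{quotients} to $\phi$ and to its real and imaginary parts.
\proofend

\vspace{1cm}

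\centerline{\textbf{\S4 \, Inner functions on domains and Riemann surfaces}}

\vspace{.5cm}

Until further notice, $H=H^\infty(D)$ and $\mu=\sigma$. To verify our criteria we need functions with
prescribed boundary modulus. The following lemma is due to Aleksandrov \cite{aleks82, aleks84}. We include
its short deduction from (R).

\begin{lem}\label{lsc}
If $\psi:S\to(0,\infty)$ is bounded and lower semicontinuous, then $|g|=\psi$ almost everywhere for some
$g\in H^\infty(D)$.
\end{lem}

\proof
Let $\Fcal=\{g\in A(D):|g|<\psi\text{ on }S\}$, regarded as a subset of $L^2(\sigma)$. For $g\in\Fcal$, the
function $\psi-|g|$ is an increasing limit of strictly positive continuous functions. If $q\in A(D)$ and
$|q|<\psi-|g|$ on $S$, then $g+\lambda q\in\Fcal$ for all $\lambda\in\T$. So (R) implies that
$V(g)\geq\int(\psi-|g|)^2d\sigma$. The limit of the sequence provided by Lemma \ref{far} belongs to
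$H^\infty(D)$ and has modulus $\psi$.
\proofend

\begin{cor}\label{riemann}
\begin{enumerate}[(a)]
\item If the boundary modulus of $f\in H^\infty(D)$ agrees almost everywhere with an upper semicontinuous
function on $S$, then $f\in J$.
\item Every bounded function on $S$ that is continuous at $\sigma$-almost every point belongs to $C^*(I)$.
\end{enumerate}
\end{cor}

\proof
In (a), after scaling and truncating, we may assume that $|f|=\psi$ almost everywhere with
$\psi:S\to[0,1/2]$ upper semicontinuous. Then $(1-\psi^2)^{1/2}$ is lower semicontinuous, so $f$ has a
Pythagorean mate by Lemma \ref{lsc}, and Theorem \ref{main} applies. In (b) it is enough to consider a function $\psi:S\to[-1,1]$. It
agrees almost everywhere with both its lower and its upper semicontinuous envelope. Hence Lemma \ref{lsc}
gives $g_\pm\in H^\infty(D)$ with $|g_\pm|^2=2\pm\psi$, and Theorem \ref{quotients} applies.
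\proofend

\textbf{Proof of Theorem \ref{fisher}.}
By Corollary \ref{riemann} we have $A(D)\subset J$ and $C(S)\subset C^*(I)$. So (a) and (c) follow from
Theorems \ref{main} and \ref{quotients}.

To prove (b), let $N\geq2$ and $\delta>0$. Choose a non-constant $g\in A(D)$ with $\|g\|\leq1$ and put
$f=N-2+\delta(2+g)$. Then $\|f\|\leq N-2+3\delta$ and $\re f\geq N-2+\delta$. Suppose that
$u_1,\dots,u_N$ are inner and $\|u_1+\dots+u_N-f\|<\delta/2$. Then
\[
\re u_i\geq\re f-\delta/2-(N-1)\geq-1+\delta/2
\]
almost everywhere, so $\Rcal(u_i)$ lies in a proper closed subarc of $\T$. By Runge's theorem, $1/z$ is a
uniform limit of polynomials on this arc. Thus $u_i$ and $1/u_i$ both belong to the closed unit ball of
$H^\infty(D)$, and $u_i$ is constant. Since $f$ is not a uniform limit of constants, it is not a uniform
limit of sums of $N$ inner functions.
\proofend

Kumar, Rastogi and Tripathi \cite[Theorem B]{KRT} approximate norm-continuous unitary-valued functions on
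the sphere almost everywhere by quotients of two-sided inner functions. Their reduction to step functions,
combined with Corollary \ref{riemann}, now gives uniform approximation.

\begin{cor}\label{operator}
Let $U$ be a norm-continuous function from $S$ into the unitary group of a Hilbert space, and let
$\epsilon>0$. Then there are a scalar inner function $v$ and a bounded analytic operator-valued function
$\Theta$ on $D$, with unitary boundary values, such that $\|U-\overline v\,\Theta\|<\epsilon$ almost everywhere
on $S$.
\end{cor}

\proof
We can partition $S$ into finitely many Borel sets $E_i$ of arbitrarily small diameter whose boundaries in $S$
are null sets. By the spectral theorem, $U$ is thus a uniform limit of step functions $\sum_i1_{E_i}U_i$
with unitaries $U_i=\sum_k\lambda_{ik}P_{ik}$ of finite spectrum, the $P_{ik}$ being the spectral
projections. Such a step function is the product of the finitely many functions
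\[
1-P_{ik}+\phi_{ik}P_{ik},\qquad\phi_{ik}=1+(\lambda_{ik}-1)1_{E_i}.
\]
By Corollary \ref{riemann} and Theorem \ref{quotients}, each of these factors is a uniform limit of
functions $\overline v\,\big(v(1-P_{ik})+uP_{ik}\big)$ with $u,v\in I$. It remains to multiply the
approximants.
\proofend

For $n\geq2$ the conditions in Theorem \ref{marshall} are genuine restrictions. The reason is a property of
slices that goes back to Range \cite{range} and Rudin \cite[Chapters 12 and 13]{rudin-cbms}. Let $D=\B_n$ or
$D=\D^n$ with $n\geq2$. The circles $\T\zeta\subset S$ are null sets. So there is a dense open set
$W\subset S$ with $\T W=W$ and $\sigma(W)<1$. Suppose that $g\in H^\infty(D)$ and $|g|\leq a$ almost
everywhere on $W$. By Fubini's theorem, the slice function $\lambda\mapsto g(\lambda\zeta)$ is bounded by
$a$ on $\D$ for almost every $\zeta\in W$. These points $\zeta$ are dense in $S$, and hence $\|g\|\leq a$.

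By Lemma \ref{lsc} there is a function $f\in H^\infty(D)$ with $|f|=(1+1_W)/4$. A Pythagorean mate $g$ would
satisfy $|g|^2=3/4$ on $W$ and $|g|^2=15/16$ on $S\setminus W$, which we have just seen to be impossible. By
Corollary \ref{global}, the inner functions do not separate the points of the Shilov boundary of
$H^\infty(D)$. This sharpens Kon's theorem \cite{kon} that they do not separate the points of the maximal
ideal space of $H^\infty(\D^n)$. Similarly, for $\phi=2\cdot1_W-1$ the function $2-\phi$ is not of the form
$|g|^2$. So the Douglas--Rudin theorem does not extend to all measurable unimodular functions on $\T^n$. This
question was raised in \cite{KRT}; the negative answer can also be derived from \cite{range}.

We close with a class of algebras for which Marshall's theorem holds without restriction. Let $R=\D/\Gamma$
be a Riemann surface with universal covering group $\Gamma$, and identify $H^\infty(R)$ with the weak$^*$
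closed algebra of $\Gamma$-invariant functions in $H^\infty(\D)\subset L^\infty(\T)$. For a character
$\chi:\Gamma\to\T$, put
\[
H^\infty_\chi=\{h\in H^\infty(\D):\ h\circ\kappa=\chi(\kappa)h\ \text{ for all }\kappa\in\Gamma\}.
\]
If $R$ is of Parreau--Widom type, then by Widom's theorem \cite{widom} (see also \cite[Chapter V]{hasumi})
there is a constant $c\in(0,1)$ such that each $H^\infty_\chi$ contains a function $h$ with $\|h\|\leq1$ and
$|h(0)|\geq c$.

\begin{cor}\label{PW}
Let $R$ be of Parreau--Widom type. Then the closed unit ball of $H^\infty(R)$ is the uniformly closed convex
hull of the inner functions in $H^\infty(R)$, and each of its elements is a uniform limit of sums of three of
them. Every $\Gamma$-invariant unimodular function in $L^\infty(\T)$ is a uniform limit of quotients of such
inner functions.
\end{cor}

\proof
By Theorems \ref{main} and \ref{quotients} it suffices to show that each $\Gamma$-invariant positive
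invertible $\psi\in L^\infty(\T)$ is the modulus of a function in $H^\infty(R)$. Let
\[
\Fcal=\{g\in H^\infty(R):\ \operatorname{ess\,inf}(\psi-|g|)>0\}\subset L^2(\T),
\]
and choose $g_j\in\Fcal$ as in Lemma \ref{far}. The limit $g$ of this sequence lies in $H^\infty(R)$. Let
$q_j$ be an outer function with $|q_j|=(\psi-|g_j|)/2$. For $\kappa\in\Gamma$, the function $q_j\circ\kappa$ is
outer and has the same modulus. Hence $q_j\in H^\infty_{\chi_j}$ for some character $\chi_j$. Take
$h_j\in H^\infty_{\overline\chi_j}$ with $\|h_j\|\leq1$ and $|h_j(0)|\geq c$. Then
$g_j+\lambda q_jh_j\in\Fcal$ for all $\lambda\in\T$, so that $\|q_jh_j\|_2^2\leq V(g_j)\to0$. By Jensen's
inequality the mean of $\log|h_j|$ over $\T$ is at least $\log c$. For $0<t<1$, the set $\{|h_j|<t\}$
therefore has normalized measure at most $\log c/\log t$, whatever $j$ is. It follows that $q_j\to0$ in
measure, and thus $|g|=\psi$.
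\proofend

\begin{thebibliography}{99}

\bibitem{aleks82} A.~B.~Aleksandrov, The existence of inner functions in the ball,
Mat. Sb. 118 (1982), 147--163.

\bibitem{aleks84} A.~B.~Aleksandrov, Inner functions on compact spaces,
Funct. Anal. Appl. 18 (1984), 87--98.

\bibitem{BGM} A.~Bernard, J.~B.~Garnett and D.~E.~Marshall, Algebras generated by inner functions,
J. Funct. Anal. 25 (1977), 275--285.

\bibitem{CG} B.~J.~Cole and T.~W.~Gamelin, Tight uniform algebras and algebras of analytic functions,
J. Funct. Anal. 46 (1982), 158--220.

\bibitem{DE} M.~Didas and J.~Eschmeier, Subnormal tuples on strictly pseudoconvex and bounded symmetric
domains, Acta Sci. Math. (Szeged) 71 (2005), 691--731.

\bibitem{DR} R.~G.~Douglas and W.~Rudin, Approximation by inner functions,
Pacific J. Math. 31 (1969), 313--320.

\bibitem{edelstein} M.~Edelstein, Farthest points of sets in uniformly convex Banach spaces,
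Israel J. Math. 4 (1966), 171--176.

\bibitem{fisher} S.~Fisher, The convex hull of the finite Blaschke products,
Bull. Amer. Math. Soc. 74 (1968), 1128--1129.

\bibitem{hasumi} M.~Hasumi, Hardy classes on infinitely connected Riemann surfaces,
Lecture Notes in Math. 1027, Springer, Berlin, 1983.

\bibitem{KP} R.~V.~Kadison and G.~K.~Pedersen, Means and convex combinations of unitary operators,
Math. Scand. 57 (1985), 249--266.

\bibitem{kon} S.~H.~Kon, Inner functions on the polydisc,
Proc. Amer. Math. Soc. 73 (1979), 338--340.

\bibitem{KRT} P.~Kumar, S.~Rastogi and R.~Tripathi, Douglas--Rudin approximation theorem for
operator-valued functions on the unit ball of $\C^d$, arXiv:2403.16401.

\bibitem{low} E.~L\o w, A construction of inner functions on the unit ball in $\C^p$,
Invent. Math. 67 (1982), 223--229.

\bibitem{marshall} D.~E.~Marshall, Blaschke products generate $H^\infty$,
Bull. Amer. Math. Soc. 82 (1976), 494--496.

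\bibitem{MR} J.~Mashreghi and T.~Ransford, Approximation in the closed unit ball, arXiv:1701.05538.

\bibitem{poletsky} E.~A.~Poletsky, Holomorphic currents,
Indiana Univ. Math. J. 42 (1993), 85--144.

\bibitem{range} R.~M.~Range, A small boundary for $H^\infty$ on the polydisc,
Proc. Amer. Math. Soc. 32 (1972), 253--255.

\bibitem{rudin-convex} W.~Rudin, Convex combinations of unimodular functions,
Bull. Amer. Math. Soc. 75 (1969), 795--797.

\bibitem{rudin-ball} W.~Rudin, Function theory in the unit ball of $\C^n$,
Springer, New York, 1980.

\bibitem{rudin-jfa} W.~Rudin, Inner functions in the unit ball of $\C^n$,
J. Funct. Anal. 50 (1983), 100--126.

\bibitem{rudin-cbms} W.~Rudin, New constructions of functions holomorphic in the unit ball of $\C^n$,
CBMS Regional Conf. Ser. in Math. 63, Amer. Math. Soc., Providence, RI, 1986.

\bibitem{widom} H.~Widom, $\mathcal H_p$ sections of vector bundles over Riemann surfaces,
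Ann. of Math. 94 (1971), 304--324.

\end{thebibliography}

\end{document}
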